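\documentclass[11pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,enumitem,hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}{Question}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bd}{\partial}
\newcommand{\kk}{\mathbf{k}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\rs}{\operatorname{ss}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\set}[1]{\left\{#1\right\}}

\begin{document}
\title{Spectral capacity beyond the nowhere coisotropic case}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Cant and Zhang proved that a compact nowhere coisotropic submanifold has spectral capacity zero. We reach the same conclusion for every compact set with no locally rigid closed subset, and in particular for every compact submanifold with no complete characteristic leaf. We also construct closed, everywhere coisotropic submanifolds of $\R^{2n}$ with spectral capacity zero, which answers a question of Cant and Zhang in the negative. This cannot happen in codimension one: a closed hypersurface in $\R^{2n}$ has the same spectral capacity as the domain it bounds, which answers a question of Ginzburg.
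\end{abstract}
\maketitle

\section{Introduction}

Let $(M^{2n},\omega)$ be a connected symplectic manifold which is semiconvex and strongly semipositive in the sense of Cant and Zhang \cite{CZ24}. The first condition asks that $M$ be closed, or that its end be the product of a positive half-symplectization with an aspherical symplectic manifold. The second asks that no sphere have $\omega>0$ and $2-n\le c_1<0$. Our main example is $\R^{2n}$.

Floer theory over $\Z/2$ assigns a spectral invariant $c(H)=c([M],H)$ to each compactly supported Hamiltonian $H$. The \emph{spectral capacities} of an open set $U$ and of a compact set $X$ are:
\[
 c(U)=\sup\set{c(H):\supp H\subset U},\qquad c(X)=\inf\set{c(U):X\subset U}.
\]
The main theorem of \cite{CZ24} says that $c(S)=0$ when $S$ is a compact submanifold which is coisotropic at none of its points. We show that this hypothesis can be weakened considerably (Theorem \ref{thm:vanishing}), and that the conclusion can hold even when $S$ is closed and coisotropic at every point (Theorem \ref{thm:example}).

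Three notions enter the first statement. The \emph{stable displacement energy} $sde(X)$ is the displacement energy of $X\times S^1$ in $M\times T^*S^1$. Following Usher \cite{Ush22}, a closed set $R$ is \emph{locally rigid} if, for each precompact open set $O$ meeting $R$, the Hamiltonian diffeomorphisms which move $\bar O$ off $R$ have Hofer norm bounded away from zero.

Finally, given a compact submanifold $S$, consider the group generated by the Hamiltonian flows of the compactly supported functions vanishing on $S$. We call an orbit of this group a \emph{complete leaf} if it is contained in $S$. The vector fields in question span $TS^{\perp\omega}$, so $S$ is coisotropic along any complete leaf. Thus a nowhere coisotropic submanifold has no complete leaves, while for a closed coisotropic submanifold they are the usual characteristic leaves.

\begin{theorem}\label{thm:vanishing}
Let $X\subset M$ be a compact set with no non-empty closed locally rigid subset. Then $sde(X)=0$ and $c(X)=0$. This applies if either:
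\begin{enumerate}[label=(\alph*)]
\item $X$ is a submanifold with no complete leaf, or
\item $X$ is covered by countably many nowhere coisotropic submanifolds.
\end{enumerate}
The equality $sde(X)=0$ requires neither semiconvexity nor semipositivity.
\end{theorem}

In case (a), $X$ may be coisotropic on a large open set. Case (b) includes all compact complex subvarieties of positive codimension in a K\"ahler manifold, however singular. It is not a formal consequence of \cite{CZ24}, since $c$ is not subadditive: a circle in $\R^2$ is the union of two arcs of capacity zero.

We prove Theorem \ref{thm:vanishing} in \S\ref{sec:proof1}. As in \cite{CZ24}, the capacity is bounded by the stable displacement energy. There the displacement is supplied by the infinitesimal results of \cite{LS94,Gur08}. Here it comes from a closure argument in a Hofer-type metric, modelled on the rigid locus of \cite{Ush14}; see also the $\gamma$-coisotropic sets of \cite{Vit22}.

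\subsection{The hypersurface case}

Theorem \ref{thm:vanishing} leaves out closed coisotropic submanifolds, and the known results point towards positivity for these. The capacity is positive for Lagrangians and for hypersurfaces of restricted contact type \cite{CZ24}, and for stable displaceable coisotropic submanifolds of aspherical manifolds \cite{Gin07}. Ginzburg asked in \cite[\S3.3.4]{Gin07} whether it is positive for every closed hypersurface in $\R^{2n}$; this is Question 1 of \cite{CZ24}. The answer is yes, and the capacity can be identified exactly.

\begin{theorem}\label{thm:boundary}
Every compact set $X\subset\R^{2n}$ satisfies $c(\bd X)=c(X)$. In particular, the spectral capacity of a closed connected hypersurface equals that of the compact domain it bounds, and is positive.
\end{theorem}

The proof, in \S\ref{sec:proof2}, rests on a sheaf-theoretic analogue of the Mayer--Vietoris property of Varolgunes \cite{Var21}. The max formulas of \cite{HLS16,GT23} are related, but concern Hamiltonians supported in domains with contact-type boundary.

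\subsection{Coisotropic submanifolds of capacity zero}

In higher codimension positivity fails.

\begin{theorem}\label{thm:example}
There is an integer $k_0$ such that, whenever $n>k\ge k_0$, the space $\R^{2n}$ contains a smooth closed connected coisotropic submanifold $N$ of codimension $k$ with $c(N)=0$.
\end{theorem}

Neither extreme codimension can occur: $k=1$ is excluded by Theorem \ref{thm:boundary}, and $k=n$ by \cite[Theorem 2]{CZ24}.

The latter result says that $\hbar(L)\le c(L)$ for a closed Lagrangian $L$, where $\hbar(L)$ is the least area of a non-constant holomorphic disk or sphere, maximized over almost complex structures. Let $\ell(N)$ be the infimum, over neighbourhoods $U$ of $N$, of $\sup\set{\hbar(L):L\subset U}$. Question 2 of \cite{CZ24} asks whether $\ell(N)>0$ for every compact coisotropic $N$. Since $\ell\le c$, Theorem \ref{thm:example} gives a negative answer.

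The idea of the proof, given in \S\ref{sec:proof3}, is to show that no non-zero sheaf has microsupport in $N$. The characteristic foliation of our example has a family of leafwise loops which bound leafwise disks in one region and have strictly positive action in another. The monodromy $\mu$ of a sheaf along these loops then behaves like a cut-off function, and $\mu$, $1-\mu$ form a partition of unity. Moving this partition around by the holonomy of the foliation localizes the sheaf more finely than the involutivity of microsupports permits.

\subsection{Remaining questions}

Stable coisotropic submanifolds of $\R^{2n}$ have positive displacement energy \cite{Gin07,Ush11}. Our argument is homological, and does not produce a displacement.

\begin{question}
Is the displacement energy of the submanifolds constructed for Theorem \ref{thm:example} equal to zero?
\end{question}

We make no attempt to minimize $k_0$. We also do not decide whether $\ell(\Sigma)>0$ for all closed hypersurfaces $\Sigma\subset\R^{2n}$.

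\section{Proofs}

The time-one map of a Hamiltonian $f$ is written $\varphi_f$. The known facts about sheaves needed in \S\ref{sec:proof2} and \S\ref{sec:proof3} are stated as \ref{S1}--\ref{S6} in Appendix \ref{sec:appendix}, where the notation is also fixed.

\subsection{Proof of Theorem \ref{thm:vanishing}}\label{sec:proof1}

We first check that (a) and (b) imply the hypothesis. We then attach a locally rigid subset to any compact set $X$, and stably displace $X$ when this subset is empty.

\subsubsection{Locally rigid sets}

The following argument is of the kind used in \cite{Ush14,Ush22}.

\begin{lemma}\label{lem:invariant}
A closed locally rigid set $R$ is invariant under the flow of every compactly supported function $f$ which vanishes on $R$.
\end{lemma}

\begin{proof}
Otherwise, after rescaling $f$, some precompact open set $O$ meeting $R$ has $\varphi_f(\bar O)\cap R=\emptyset$. Approximate $f$ uniformly by $f_j=\lambda_j\circ f$, where $\lambda_j$ vanishes near $0$. Then $\varphi_{f_j}$ fixes $R$ pointwise, so $\varphi_{f-f_j}=\varphi_{f_j}^{-1}\varphi_f$ moves $\bar O$ off $R$. Its Hofer norm tends to zero, a contradiction.
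\end{proof}

Let $R\subset X$ be non-empty, closed and locally rigid. In case (a), Lemma \ref{lem:invariant} shows that $R$ contains a complete leaf, which is excluded.

In case (b), write each submanifold as a countable union of compact sets. Baire's theorem gives an open set $O$ and a nowhere coisotropic submanifold $S$ with $\emptyset\ne R\cap O\subset S$. Given $x\in R\cap O$, pick $f$ supported in $O$ and vanishing on $S$, whose Hamiltonian vector field is not tangent to $S$ at $x$. Then $f$ vanishes on $R$ and its flow moves $x$ off $R$, contrary to Lemma \ref{lem:invariant}.

\subsubsection{The rigid part of a compact set}

Let $(x,t,p)$ be coordinates on $M\times[0,1]\times\R$. A function $F_s(x,t)$, with time variable $s\in[0,1]$, generates the Hamiltonian flow which fixes $t$, moves $x$ along the vector field of $F_s(-,t)$, and has $\dot p=\bd_tF_s$.

Let $\PP$ be the group of time-one maps of those $F$ which have compact support in $x$ and vanish at $t=0$. Let $\|\theta\|$ be the infimum of $\sup|F|$ over all such $F$ generating $\theta$. By the usual composition formulas, this is a conjugation-invariant pseudo-norm. The functions $F$ vanishing for $x$ near $X$ generate a subgroup $\PP_X$, with closure $\bar\PP_X$. For $f\in C^\infty_c(M)$ let $[f]\in\PP$ be generated by $tf(x)$, and set:
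\[
 \mathfrak g=\set{f:[af]\in\bar\PP_X\text{ for all }a\in\R}.
\]
Let $R$ be the complement of the union of all open sets $O$ with $C^\infty_c(O)\subset\mathfrak g$. It is a closed subset of $X$.

\begin{lemma}\label{lem:core}
The set $R$ is locally rigid, and $C^\infty_c(M\setminus R)\subset\mathfrak g$.
\end{lemma}

\begin{proof}
The elements $[f/m][g/m]$ and $[(f+g)/m]$ have generating functions which differ by $O(m^{-2})$. By bi-invariance, $([f/m][g/m])^m$ converges to $[f+g]$. Hence $\mathfrak g$ is a vector space, and the second assertion follows from a partition of unity.

Suppose that $\chi_j(\bar O)\cap R=\emptyset$, where the Hofer norm of $\chi_j$ tends to zero. After normalizing and reparametrizing, $\chi_j$ is the end of an isotopy $\chi_j^s$ whose Hamiltonian is bounded by $\epsilon_j\to0$. For $f\in C^\infty_c(O)$ we have:
\[
 \chi_j[f]\chi_j^{-1}=[f\circ\chi_j^{-1}]\in\bar\PP_X.
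\]
The isotopy $\chi_j^s[f](\chi_j^s)^{-1}[f]^{-1}$ is generated by a function which vanishes at $t=0$ and is bounded by $2\epsilon_j$. Therefore $[f]\in\bar\PP_X$. This holds for all $f\in C^\infty_c(O)$, so $O$ misses $R$.
\end{proof}

\subsubsection{Stable displacement}

Under the hypothesis of the theorem $R$ is empty, so $\mathfrak g=C^\infty_c(M)$. We finish with a version of the suspension construction for loops, as in \cite{Pol98}.

Fix $\delta>0$ and $f\in C^\infty_c(M)$ equal to $\delta$ near $X$. There is $\psi\in\PP_X$ such that $\theta=[f]\psi^{-1}$ is the end of an isotopy $\theta_s$ generated by some $F$ with $|F|\le\delta/2$. For $x\in X$ we have $\theta(x,t,p)=(x,t,p+\delta)$.

Let $\zeta_s$ be the flow of $F_s(-,1)$ on $M$, and let $\eta_s$ be generated by $G_s(x,t)=tF_{st}(x,1)$. Then $\eta_s$ moves $x$ to $\zeta_{st}(x)$, and $\eta_1$ changes $p$ by:
\[
 \int_0^1\frac{d}{ds}\big(sF_{st}(\zeta_{st}(x),1)\big)\,ds=F_t(\zeta_t(x),1).
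\]
Thus $\eta_1^{-1}\theta_1$ raises $p$ by at least $\delta/2$ at points with $x\in X$. The isotopy $\eta_s^{-1}\theta_s$ is generated by $L_s=(F_s-G_s)\circ\eta_s$, which is bounded by $\delta$ and vanishes at both $t=0$ and $t=1$.

Let $\lambda:[0,1]\to[0,1]$ be non-decreasing, equal to $0$ near $0$ and to $1$ near $1$. The function:
\[
 L_s(x,\lambda(t))+\tfrac{\delta}{2}(t-\lambda(t))
\]
is smooth on $M\times T^*S^1$ and bounded by $3\delta/2$. On $X\times S^1$ its time-one map raises $p$ by at least $\frac\delta2\lambda'+\frac\delta2(1-\lambda')=\frac\delta2$. After a cut-off, it displaces a neighbourhood of $X\times S^1$ with Hofer length at most $3\delta$. Hence $sde(X)=0$.

For $M$ semiconvex and strongly semipositive, \cite[\S2.1.1]{CZ24} proves that $c(U)$ is at most the supremum of $sde(K)$ over compact sets $K\subset U$. So $c(X)\le3\delta$ for every $\delta>0$.\hfill$\square$

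\subsection{Proof of Theorem \ref{thm:boundary}}\label{sec:proof2}

\subsubsection{A Mayer--Vietoris square}

\begin{lemma}\label{lem:square}
Let $F\in\T(Q)$ have compact reduced microsupport. Let $h_1,h_2$ be autonomous Hamiltonians on $T^*Q$, constant outside a compact set. Suppose that $h_1\ge0$, $h_2\ge0$ and $h_1h_2=0$ along every trajectory of $h_1$ starting in $\rs(F)$. Then there is a cartesian square of continuation maps:
\[
 \begin{array}{ccc}
 F&\longrightarrow&\Phi_{h_1}F\\
 \downarrow&&\downarrow\\
 \Phi_{h_2}F&\longrightarrow&\Phi_{h_2}\Phi_{h_1}F.
 \end{array}
\]
\end{lemma}

\begin{proof}
Let $G$ be the two-parameter family in \eqref{eq:two}. By \ref{S2}, its microsupport satisfies:
\begin{equation}\label{eq:cone}
 \sigma_1\le0,\qquad\sigma_2\le0,\qquad\sigma_1\sigma_2=0.
\end{equation}
Restrict the parameters to $[0,1]^2$, $\set1\times[0,1]$, $[0,1]\times\set1$ and $\set{(1,1)}$, and push forward to $Q\times\R$. By \ref{S4} the restriction maps form a square as in the statement. The stalk of its total fibre at $y\in Q\times\R$ is $\Gamma_c([0,1)^2;G_y)$, where $G_y=G|_{\set y\times\R^2}$. The microsupport of $G_y$ again satisfies \eqref{eq:cone}, by \cite[Corollary 6.4.4]{KS90}. We show that this stalk is zero.

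In the coordinates $u=s_1-s_2$, $w=s_1+s_2$ we have:
\[
 [0,1)^2=\set{f_0(u)\le w<f_1(u)},\qquad f_0=|u|,\quad f_1=\max\set{|u|,2-|u|}.
\]
For $\epsilon=4^{-j}$ put $f_i^\epsilon=(1-\epsilon)f_i*\rho_\epsilon-2\epsilon$, where $\rho_\epsilon$ is a mollifier supported in $[-\epsilon,\epsilon]$. These smooth functions have slopes in $(-1,1)$, lie strictly below $f_i$, and increase to $f_i$ as $j\to\infty$. Moreover $f_0^\epsilon\le f_1^\epsilon$, with equality for $|u|\ge2$.

Let $O_i^\epsilon=\set{w>f_i^\epsilon(u)}$. Every non-zero conormal to the graph of a convex combination of $f_0^\epsilon$ and $f_1^\epsilon$ has $\sigma_1\sigma_2>0$. The non-characteristic deformation lemma \cite[Proposition 2.7.2]{KS90}, \cite{RS18} therefore gives $\Gamma(O_0^\epsilon;G_y)\cong\Gamma(O_1^\epsilon;G_y)$. In other words, the fibre of the morphism of sheaves $\Gamma_{O_0^\epsilon}G_y\to\Gamma_{O_1^\epsilon}G_y$ has no cohomology on $\R^2$.

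These fibres are supported in a fixed compact set, and one sees on stalks that their colimit is $(G_y)_{[0,1)^2}$. Compactly supported cohomology commutes with colimits, so $\Gamma_c([0,1)^2;G_y)=0$.
\end{proof}

\subsubsection{Filling in the boundary}

Let $O$ be an open neighbourhood of $\bd X$. Then $O\cup X$ is open, and it is enough to prove $c(O\cup X)\le c(O)$. By monotonicity, $c(O\cup X)$ is the supremum of $c(K)$ over autonomous $K$ supported in $O\cup X$ with $0\le K\le b$ and $K=b$ near $X$, for some $b>0$.

Given such a $K$, choose $K'$ supported in the interior of $X$, with $0\le K'\le b$ and $K'=b$ near $X\setminus O$. Then $K-K'$ is non-negative and supported in $O$. We claim that $c(K)\le c(K-K')$. Since $c(K)\le b$, it suffices to show $c(K)\le a$ whenever $c(K-K')<a<b$.

Apply Lemma \ref{lem:square} to $\LL(-b)$ and the lifts of $b-K$ and $K'$, which are commuting non-negative functions with product zero. We obtain an exact triangle:
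\[
 \LL(-b)\to\LL(-K)\oplus\LL(K'-b)\to\LL(K'-K)\to\LL(-b)[1].
\]
By \ref{S6} there is an essential morphism $v:\LL(0)\to T_a\LL(K'-K)$. Since $a<b$, there are no non-zero morphisms of any degree from $\LL(0)=\kk_{\set{t\ge0}}$ to $T_a\LL(-b)=\kk_{\set{t\ge a-b}}$. Hence $v$ lifts to a pair:
\[
 v_1:\LL(0)\to T_a\LL(-K),\qquad v_2:\LL(0)\to T_a\LL(K'-b).
\]
Over the point $\infty\in S^{2n}$, $v_2$ is a morphism $\kk_{[0,\infty)}\to\kk_{[a-b,\infty)}$, and so is zero. For $t\gg0$ it is a constant scalar, which must then vanish. Thus $v_1$ is essential, and $c(K)\le a$.

This proves $c(\bd X)=c(X)$. If $X$ has interior then it contains a ball, so $c(X)>0$.\hfill$\square$

\subsection{Proof of Theorem \ref{thm:example}}\label{sec:proof3}

We first reduce the theorem to a statement about sheaves. We then construct a foliation, realize it on a coisotropic submanifold of a cotangent bundle, and show that this submanifold carries no sheaf. The last step transfers the example to $\R^{2n}$.

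\subsubsection{A vanishing criterion}

The next result is in the spirit of the comparison between sheaves and symplectic cohomology in \cite{KSZ23}, but needs no contact-type hypothesis.

\begin{proposition}\label{prop:criterion}
If $X\subset T^*\R^n$ is compact and $\T_X(\R^n)=0$, then $c(X)=0$.
\end{proposition}

\begin{proof}
Let $X_j$ be the closed $1/j$-neighbourhood of $X$, and let $Q=S^{2n}$. As in \S\ref{sec:graph}, regard $Y=X\times X$ and $Y_j=X_j\times X_j$ as subsets of $T^*Q$.

First, $\T_Y(Q)=0$. Indeed, the linear symplectic group is connected, so a compactly supported Hamiltonian diffeomorphism of $T^*\R^{2n}$ takes $Y$ to a compact subset of $T^*\R^n\times X$. An object with reduced microsupport in that subset vanishes over each slice $\set q\times\R^n$, and over $\infty$, by \ref{S1} and \ref{S2}. Now use \ref{S3}.

Second, let $H\ge0$ be autonomous and supported in $X_j$, and let $C_H$ be the cone of the continuation map $\LL(-H)\to\LL(0)$. We claim that $C_H\in\T_{Y_j}(Q)$. Both terms have reduced microsupport in $0_Q\cup Y_j$. Given $y\in0_Q\setminus Y_j$, choose $h_2\ge0$ compactly supported in $T^*Q\setminus Y_j$ with $y\notin\varphi_{h_2}(0_Q)$. Lemma \ref{lem:square}, with $h_1$ the lift of $H$, shows that $C_H$ is also the cone of a map $\Phi_{h_2}\LL(-H)\to\Phi_{h_2}\LL(0)$. Hence $y\notin\rs(C_H)$, proving the claim.

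Now let $u_j:\LL(0)\to L_j$ be the universal morphism to an object of $\T_{Y_j}(Q)$, given by \ref{S1}. The $L_j$ form a direct system whose colimit lies in $\T_Y(Q)$, and so is zero. The set $Y_1$ is displaceable, so by \ref{S5} there is $b>0$ with $\tau_b=0$ on $\T_{Y_1}(Q)$.

Fix $\epsilon>0$, and abbreviate $\kk_{Q\times I}$ to $\kk_I$. For any sheaf $L$, the natural map:
\[
 \operatorname{Hom}(\kk_{[0,\infty)},L)\to\operatorname{Hom}(\kk_{[-\epsilon,b)},L)
\]
is restriction in relative cohomology, from the pair $Q\times(\R,(-\infty,0))$ to the pair $Q\times((-2\epsilon,b),(-2\epsilon,-\epsilon))$. It factors through the cohomology of the compact pair $Q\times([-2\epsilon,b],[-2\epsilon,-\epsilon])$, which commutes with colimits. So it kills $u_j$ for some $j$.

For this $j$, the composite $\kk_{[-\epsilon,\infty)}\to\LL(0)\to L_j$ factors through $\tau_{b+\epsilon}:\kk_{[-\epsilon,\infty)}\to\kk_{[b,\infty)}$. By naturality of $\tau$ and the choice of $b$, this composite is zero. For every $H$ as above, $\LL(0)\to C_H$ factors through $u_j$. Hence $\kk_{[-\epsilon,\infty)}\to\LL(0)$ lifts to $\LL(-H)$. The lift is essential, so $c(H)\le\epsilon$ by \ref{S6}. Monotonicity gives $c(X)\le\epsilon$.
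\end{proof}

\subsubsection{A foliation with a first integral}

From now on, a \emph{presymplectic} manifold is one with a closed two-form $\omega$ of constant rank two, and its \emph{leaves} are those of $\ker\omega$. A product with an auxiliary manifold carries the pulled-back form. Let $B=\R^2/\Z^2$, with the form $dx\wedge dy$.

\begin{lemma}\label{lem:W}
There is a compact oriented presymplectic manifold $W^{15}$ with non-empty boundary, whose interior contains $B$ with a product neighbourhood, and a smooth function $H\ge0$ on $W$, such that:
\begin{enumerate}
\item $\omega$ has rank two on $\bd W$,
\item every leaf meets $B$,
\item $H$ is constant on leaves, vanishes near $\bd W$, and is not identically zero.
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{Step 1: two coverings.} Let $B'=\R^2/(2\Z\times\Z)$. The maps $p_1(x,y)=(x,y)$ and $p(x,y)=(x/2,2y)$ are area-preserving double covers $B'\to B$. Regard the annulus $A=\set{|x|\le1/4}$ as a subset of both tori.

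Let $D\subset B$ be a disk centred at $(1/2,0)$. Each of $p_1^{-1}(D)$ and $p^{-1}(D)$ consists of two disks in the connected open set $B'\setminus A$. If $D$ is small, there is an area-preserving diffeomorphism $\psi$, supported in $B'\setminus A$, which maps $p_1^{-1}(D)$ onto $p^{-1}(D)$ and satisfies $p\circ\psi=p_1$ on $p_1^{-1}(D)$. Put $p_2=p\circ\psi$, and fix a non-zero function $H\ge0$ supported in $D$. Then:
\[
 H\circ p_1=H\circ p_2,\qquad p_1|_A=\mathrm{id},\qquad p_2|_A=p|_A:A\to\operatorname{int}A.
\]

\emph{Step 2: gluing along the coverings.} Choose embeddings $j_1,j_2:B'\to\R^3\times0\subset\R^4\subset S^4$ with disjoint images, and let $o=(0,0,0,1)$. For small $\epsilon$, the maps:
\[
 \iota_i:B'\times D^4\to B\times S^4,\qquad\iota_i(b,w)=(p_i(b),j_i(b)+\epsilon w),
\]
are disjoint form-preserving embeddings. Remove the interiors of their images and identify $\iota_1(b,w)$ with $\iota_2(b,\bar w)$ for $|w|=1$, using radial collars. Here $w\mapsto\bar w$ is a reflection fixing $o$.

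The result is a closed oriented presymplectic manifold $P$, and $H$ descends to a function on $P$ which is constant on leaves. Each sphere $\set b\times S^4$ has only lost four disjoint balls, so every leaf of $P$ meets $B=B\times\set o$.

For $a\in A$, follow the segment from $o$ to $j_1(a)+\epsilon o$ in $\set a\times\R^4$, and then the segment from $j_2(a)+\epsilon o$ to $o$ in $\set{p(a)}\times\R^4$. After reparametrization this is a smooth homotopy $f_s:A\to P\setminus\supp H$ along the leaves, with $f_0(a)=(a,o)$ and $f_1=f_0\circ p$. Since it runs along the leaves, the map $f:A\times[0,1]\to P$ is form-preserving.

\emph{Step 3: a closed transversal missing $\supp H$.} We use the construction of Hirsch's foliation \cite{Hir75}. Let $V=A\times D^2$, with corners rounded. The map:
\[
 \kappa(x,y,w)=(x/2,\,2y,\,\tfrac12e^{2\pi iy}+\tfrac14w)
\]
is a form-preserving embedding of $V$ into its interior. Gluing the two boundary components of $V\setminus\operatorname{int}\kappa(V)$ by $\kappa$ gives a closed presymplectic four-manifold $Y$.

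Let $\lambda:V\to[0,1]$ equal $1$ near $\bd V$ and $0$ near $\kappa(V)$. Because $f_1=f_0\circ p$, the formula $(a,w)\mapsto f_{\lambda(a,w)}(a)$ defines a smooth form-preserving map $Y\to P\setminus\supp H$. Pair it with an embedding $Y\to S^9\setminus\set{o'}$ for some point $o'$. This embeds $Y$ in $P\times S^9$, away from $\supp H$ and from $B=B\times\set{(o,o')}$. Since $\omega$ has rank two on $Y$, the embedding is transverse to the leaves.

\emph{Step 4: removing the transversal.} Take a thin tubular neighbourhood of $Y$ whose fibres lie in leaves, and let $W$ be the complement of its interior. On the tube $\omega$ is pulled back from $Y$, which gives (1). Since $Y$ has codimension greater than one, a leafwise path with endpoints in $W$ can be pushed off $Y$, and then out of the tube. This gives (2), and (3) holds by construction.
\end{proof}

\subsubsection{Spinning and adding holonomy}\label{sec:E}

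Join $\bd W$ to $B$ by an embedded arc in a leaf, transverse to $\bd W$ and in general position. A foliation is a product along such an arc. So we can extend a product neighbourhood of $B$ to a chart:
\begin{equation}\label{eq:chart}
 \big(B\times I\times(1,3)\big)\cup\big(U\times I\times[0,3)\big)\subset W,
\end{equation}
on which $\omega$ and $H$ are pulled back from $B$. Here $I$ is an open cube centred at $0\in\R^{12}$, $U\subset B$ is a small open disk on which $H$ vanishes, and the last coordinate $r$ is zero exactly on $\bd W$. We will shrink this chart slightly, several times, without changing notation.

Let $\nu=TW/\ker\omega$. Let $\hat W\to W$ be the fibre product of the oriented orthonormal frame bundle, the unit circle bundle of $\nu$, and finitely many circle bundles whose Euler classes span $H^2(W;\R)$. This is a principal bundle with compact connected group. Its total space is parallelizable, and on it $\nu$ has a symplectic frame and $\omega$ has a primitive $\hat\alpha$.

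Write $Z$ and $Z_U$ for the parts of $\hat W$ over $B$ and $U$. The chart \eqref{eq:chart} deformation retracts onto $B$. Hence we may assume that, over the chart, the bundle is pulled back from $B$, the frame is pulled back from $Z$, and, after adding an exact form, $\hat\alpha$ is the pull-back of a one-form $\alpha_Z$ on $Z$.

Extend $r$ to a boundary defining function on $\hat W$, and form the closed hypersurface:
\[
 E'=\set{(\xi,w)\in\hat W\times\C:|w|^2=r(\xi)}.
\]
Over the chart it is the union of $Z\times\Omega'$ and $Z_U\times\Omega_U$, where:
\[
 \Omega'=I\times\set{1<|w|^2<3},\qquad\Omega_U=I\times\set{|w|^2<5/2}.
\]
Now $\Omega'$ is a hypersurface in $I\times(1,3)\times\C$. Modify it by attaching sixteen small disjoint tubes $[0,1]\times S^{13}$, each on one side of $\Omega'$, in the region $\set{|w|^2>5/2,\ \operatorname{Re}w>0}$. Call the result $\Omega$, and let $E$ be obtained from $E'$ by replacing $Z\times\Omega'$ with $Z\times\Omega$. We call $(Z\times\Omega)\cup(Z_U\times\Omega_U)$ the \emph{model region}.

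As a two-sided hypersurface in $\hat W\times\C$, the manifold $E$ is stably parallelizable. The projection $TE\to\nu$ is onto; along $w=0$ this is Lemma \ref{lem:W}(1). Hence $\omega$ has rank two on $E$.

Write $w=|w|e^{2\pi is}$. Let $\beta_0=\chi(s)\,ds$, where $\chi\ge0$ is supported near $s=1/2$ and $\chi(1/2)>0$. For $1\le i\le16$, let $\beta_i$ be the pull-back to the $i$th tube of a compactly supported one-form on $(0,1)$ with integral one. The closed forms $\beta_0,\dots,\beta_{16}$ have disjoint supports. Let $H_0=H$, and let $H_1,\dots,H_{16}$ be the following functions on $B$:
\begin{equation}\label{eq:trig}
 a\cos2\pi jx,\quad a\sin2\pi jx,\quad a\cos2\pi jy,\quad a\sin2\pi jy,
\end{equation}
where $j\in\set{1,2}$ and $a\in\set{1,\sqrt2}$. Define:
\[
 \alpha=\hat\alpha-\sum_{i=0}^{16}H_i\beta_i.
\]
This is a smooth one-form on $E$, since $H_0$ vanishes near $w=0$.

Using a partition of unity, lift the frame of $\nu$ to vector fields $e_1,e_2$ on $E$ which annihilate $ds$ near $\supp H_0$ and are fixed vector fields on $Z$ in the model region. Then $d\alpha(e_1,e_2)=1$. Also $(d\alpha)^2=0$, because $\omega\wedge dH_i=0$ and the $\beta_i$ have disjoint supports. So $(E,d\alpha)$ is presymplectic.

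Let $q_0=(0,\sqrt2)\in\Omega$. We claim that \emph{every leaf of $d\alpha$ meets $Z\times\set{q_0}$}. A leaf through a point with $w=0$ contains nearby points with $w\ne0$. Outside $Z\times\Omega$, each page $\set{s=\mathrm{const}}$ is identified with part of $\hat W$, and the leaves of $\hat W$ in a page are tangent to $\ker d\alpha$. By Lemma \ref{lem:W}(2), every leaf therefore reaches $Z\times\Omega$. There $\ker d\alpha$ projects onto $T\Omega$. As $Z$ is compact and $\Omega$ is connected, the claim follows.

\subsubsection{The coisotropic submanifold}

We thicken the graph of $\alpha$ by a small circle. An explicit formula lets us keep track of the model region.

For $\xi\in E$, let $\phi(\xi,u,v)$ be the point reached by following $e_1$ for time $u$ and then $e_2$ for time $v$. Let $S(\xi,u,v)$ be the integral of $\alpha$ along this path. Then:
\[
 \phi^*\alpha-dS=\lambda_{u,v}+g\,du,
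\]
where the $\lambda_{u,v}$ are one-forms on $E$, and $g$ vanishes when $v=0$. Taking the exterior derivative and evaluating at $u=v=0$ gives:
\[
 \bd_vg=-1,\qquad\bd_u\lambda=d\alpha(e_1,-),\qquad\bd_v\lambda=d\alpha(e_2,-).
\]
Consequently, near $E\times0$, the map $J(\xi,u,v)=\lambda_{u,v}(\xi)\in T^*_\xi E$ is an embedding, and $\Psi=(\phi,u,g)$ is a diffeomorphism between neighbourhoods of $E\times0$ in $E\times\R^2$. The pull-back by $J$ of the canonical two-form is $\phi^*d\alpha+du\wedge dg$. Thus $J\Psi^{-1}$ pulls it back to $d\alpha\oplus\omega_{\R^2}$. For small $\epsilon$ set:
\[
 N=J\Psi^{-1}(E\times\bd D^2_\epsilon)\subset T^*E.
\]
This closed submanifold has dimension $\dim E+1$, and the symplectic form has rank two on it. It is therefore coisotropic. Its characteristic leaves correspond to the products of the leaves of $d\alpha$ with the circle.

The same construction applied to $(Z,\alpha_Z,e_1,e_2)$ gives a closed coisotropic submanifold $N_0\cong Z\times S^1$ of $T^*Z$, which meets every cotangent fibre in a circle. Its leaves are the fibres of the projection $\pi:N_0\to B$.

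In the model region $\phi$ only moves the $Z$ coordinate, and $\beta_i(e_j)=0$. Hence $S$, $g$ and $\Psi$ are those of $Z$, and $\lambda_{u,v}$ differs from its counterpart on $Z$ by $-\sum(H_i\circ\phi)\beta_i$. After shrinking the model region slightly and taking $\epsilon$ small, the part of $N$ over it is:
\begin{equation}\label{eq:model}
 \Big\{\big(n,\ q,\ -\textstyle\sum_iH_i(\pi(n))\,\beta_i(q)\big):n\in N_0\Big\},
\end{equation}
where the sum is zero over $Z_U\times\Omega_U$. By \S\ref{sec:E}, every leaf of $N$ has points over $Z\times\set{q_0}$.

\subsubsection{Absence of sheaves}

\begin{proposition}\label{prop:nosheaf}
It holds that $\T_N(E)=0$.
\end{proposition}

\begin{proof}
Suppose that $F\in\T_N(E)$ is non-zero, and let $F_0\in\T(Z)$ be its restriction over $Z\times\set{q_0}$. By \ref{S2} and \eqref{eq:model}, $\rs(F_0)\subset N_0$. All the $\beta_i$ vanish near $q_0$, so by \ref{S4} the object $F$ is pulled back from $F_0$ near $Z\times\set{q_0}$. Since $\rs(F)$ is a non-empty union of leaves of $N$, it has points over $Z\times\set{q_0}$. Thus $F_0\ne0$.

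\emph{Step 1: symmetries of $F_0$.} Let $\Gamma$ be the group of diffeomorphisms of $B$ generated by $\varphi_{H_1},\dots,\varphi_{H_{16}}$.

For $i\ge1$, extend $H_i\circ\pi$ to a compactly supported function on $T^*Z$. Its flow preserves $N_0$ and covers the flow of $H_i$, because it is constant on the leaves of $N_0$. Pull $F$ back along a loop in $\Omega$, based at $q_0$, which passes once through the $i$th tube and avoids the supports of the other $\beta_j$. By \eqref{eq:model}, the resulting family lies in $\set{\sigma=-h_s}$, where $h_s$ is the extension multiplied by a function of $s$ with integral one. So \ref{S3} gives $\Phi_hF_0\cong F_0$.

By composition, for each $\gamma\in\Gamma$ we obtain an autoequivalence $\Phi_\gamma$ of $\T(Z)$ with $\Phi_\gamma F_0\cong F_0$. It acts on reduced microsupports by a diffeomorphism which preserves $N_0$ and covers $\gamma$.

Every orbit of $\Gamma$ on ordered pairs of distinct points of $B$ is dense. Indeed, by \eqref{eq:trig}, the closure of $\Gamma$ contains the shears $(x,y+f(x))$ and $(x+f(y),y)$, for all $f$ in the span of the sines and cosines of frequencies $1$ and $2$. Such an $f$ can take arbitrary values at two distinct points of the circle. Hence three shears take any pair to $((0,0),(0,1/2))$.

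\emph{Step 2: a partition of unity.} We construct $\mu\in\operatorname{End}(F_0)$ and objects $G',G''\in\T(Z)$ such that $\mu$ factors through $G'$, $1-\mu$ factors through $G''$, and neither $\rs(G')$ nor $\rs(G'')$ contains $N_0$.

Let $q(s)=(0,\sqrt2e^{2\pi is})\in\Omega$. By \eqref{eq:model}, the pull-back of $F$ along this loop has $\sigma=-H(\pi(n))\chi(s)\le0$. Pick $z_1\in Z$ over a maximum of $H$. Since $\epsilon$ is small, the inequality is strict over $(z_1,q(1/2))$.

Let $f$ be a function on $E$, supported close to this point, whose differential $d_Zf$ along $Z$ is non-zero there. Translating the variable $t$ by $f$, with the appropriate sign, changes $F$ into an object with reduced microsupport in $N+df$, and does not change it away from $\supp f$. Let $G$ be the pull-back of the new object along $q(s)$. If $f$ is $C^1$-small, $G$ still satisfies $\sigma\le0$. Define $\mu$ to be the continuation map:
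\[
 \mu:F_0=G_0\to G_{1/2}\to G_1=F_0,
\]
and put $G'=G_{1/2}$. Over $z_1$, the set $\rs(G')$ lies in a non-trivial translate of the non-empty compact set $N_0\cap T^*_{z_1}Z$. Hence it does not contain $N_0$.

The loop $q(s)$ lies in the convex set $\Omega_U$. By \eqref{eq:model} and \ref{S4}, the restriction of $F$ over $Z_U\times\Omega_U$ is pulled back from $Z_U$, and $f$ vanishes there. So $\mu$ restricts to the identity over $Z_U$. By adjunction, the composite of $(F_0)_{Z_U\times\R}\to F_0$ with $1-\mu$ is zero. Therefore $1-\mu$ factors through the cone $G''=(F_0)_{(Z\setminus Z_U)\times\R}$. The set $\rs(G'')$ has no points over $Z_U$, so it does not contain $N_0$ either.

We record that the sets:
\[
 O'=\pi(N_0\setminus\rs(G')),\qquad O''=\pi(N_0\setminus\rs(G''))
\]
are open and non-empty. Transporting $\mu$ by $\Phi_\gamma$ gives $\mu_\gamma\in\operatorname{End}(F_0)$ such that $\mu_\gamma$ factors through $\Phi_\gamma G'$ and $1-\mu_\gamma$ factors through $\Phi_\gamma G''$.

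\emph{Step 3: a telescope.} Fix a non-zero class $v$ in the cohomology of a stalk of $F_0$, and a sequence $\gamma_1,\gamma_2,\dots$ in which each element of $\Gamma$ occurs infinitely often. Inductively choose:
\[
 a_j\in\set{\mu_{\gamma_j},\,1-\mu_{\gamma_j}}\quad\text{with}\quad a_j\cdots a_1v\ne0.
\]
This is possible because the two options add up to the identity. Let:
\[
 F_\infty=\operatorname{colim}\big(F_0\xrightarrow{a_1}F_0\xrightarrow{a_2}F_0\to\cdots\big).
\]
The class $v$ survives, so $F_\infty\ne0$. By \ref{S1}, $\rs(F_\infty)$ is a non-empty subset of $N_0$. It is a union of leaves, and so equals $\pi^{-1}(C)$ for some non-empty $C\subset B$.

For each $\gamma$, one of $\mu_\gamma$ and $1-\mu_\gamma$ occurs infinitely often among the $a_j$. Then $F_\infty$ is also a sequential colimit of copies of $\Phi_\gamma G'$, or of copies of $\Phi_\gamma G''$. By \ref{S1}, $C$ misses at least one of $\gamma(O')$ and $\gamma(O'')$.

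If $C$ had two distinct points, Step 1 would give $\gamma$ with one of them in $\gamma(O')$ and the other in $\gamma(O'')$. So $C$ is a single point $b$. Choose a function $h$ on $B$ with $h(b)=0$ and $dh(b)\ne0$, and extend $h\circ\pi$ to $T^*Z$ with compact support. The extension vanishes on $\rs(F_\infty)=\pi^{-1}(b)$, but its flow does not preserve this set. This contradicts involutivity.
\end{proof}

\subsubsection{Passing to Euclidean space}

Since $E$ is stably parallelizable, it embeds with trivial normal bundle in some $\R^{k_0}$. Let $n>k\ge k_0$, and put $j=k-\dim E$ and $m=n-k$. A tubular neighbourhood gives an open embedding $E\times\R^{j+m}\subset\R^n$, and hence:
\[
 N'=N\times(S^1)^j\times S^{2m-1}\subset T^*E\times\C^j\times\C^m\subset T^*\R^n.
\]
This is a closed coisotropic submanifold of codimension $(\dim E-1)+j+1=k$.

An object of $\T_{N'}(\R^n)$ vanishes over the complement of $E\times\R^{j+m}$. By \ref{S2}, its restriction over each slice $E\times\set{\mathrm{pt}}$ lies in $\T_N(E)$, which is zero by Proposition \ref{prop:nosheaf}. Thus $\T_{N'}(\R^n)=0$, and Proposition \ref{prop:criterion} gives $c(N')=0$. Any connected component of $N'$ has the required properties.\hfill$\square$

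\appendix

\section{Spectral invariants from the microlocal perspective}\label{sec:appendix}

This appendix states the known results used above.

\subsection{The Tamarkin category}

Let $\kk=\Z/2$. Sheaves are objects of the unbounded derived $\infty$-category of sheaves of $\kk$-vector spaces, and all functors are derived. For the microsupport $SS$ see \cite{KS90}, and \cite{RS18} for the unbounded setting.

For a manifold $Q$, let $(q,t;\xi,\tau)$ be coordinates on $T^*(Q\times\R)$. The \emph{Tamarkin category} $\T(Q)$ is the left orthogonal of the sheaves on $Q\times\R$ with $SS\subset\set{\tau\le0}$; see \cite{Tam18,GS14}. It is preserved by colimits, by pull-back in the variable $q$, and by $F\mapsto F_{A\times\R}$ for $A\subset Q$ locally closed. The \emph{reduced microsupport} $\rs(F)\subset T^*Q$ is the closure of:
\[
 \set{(q,\xi/\tau):(q,t;\xi,\tau)\in SS(F),\ \tau>0}.
\]
For closed $X$, we write $\T_X(Q)$ for the full subcategory on which $\rs(F)\subset X$. A \emph{family} is an object $G\in\T(Q\times\Theta)$, with $\Theta\subset\R^d$ open and convex, such that $\rs(G)$ is proper over $Q\times\Theta$. We write $G_s$ for its restriction at $s\in\Theta$, and $\sigma$ for the covector dual to $s$.

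\begin{enumerate}[label=(S\arabic*),series=facts]
\item\label{S1} An object is zero if and only if its reduced microsupport is empty. The subcategory $\T_X(Q)$ is closed under shifts, cones and colimits, and its inclusion has a left adjoint \cite{GS14,GV24,KSZ23}.

\item\label{S2} If $\rs(F)$ is proper over $Q$, then every non-zero covector in $SS(F)$ has $\tau>0$ \cite{GS14}. Every smooth map $f:Q'\to Q$ is then non-characteristic, and $\rs(f^*F)$ is contained in the set of pull-backs of covectors in $\rs(F)$ \cite[Proposition 5.4.13]{KS90}.

\item\label{S3} A compactly supported Hamiltonian $h_s$ on $T^*Q$ induces an autoequivalence $\Phi_h$ of $\T(Q)$ with $\rs(\Phi_hF)=\varphi_h(\rs(F))$. If $\rs(F)$ is compact, there is a one-parameter family $G$, unique up to isomorphism, with $G_0\cong F$ and $\rs(G)\subset\set{\sigma=-h_s}$. It satisfies $G_1\cong\Phi_hF$ \cite[\S3]{GKS12}.

\item\label{S4} If a one-parameter family $G$ has $\sigma\le0$ on $\rs(G)$, then the push-forward of $G|_{\set{a\le s\le b}}$ to $Q\times\R$ restricts isomorphically to $G_a$. Restricting to $s=b$ instead defines the \emph{continuation map} $G_a\to G_b$. These maps are compatible with composition and with restriction to open subsets of $Q$. A family with $\sigma=0$, in any number of parameters, is pulled back from $\T(Q)$, and its continuation maps are then the identity \cite[\S\S5.2, 5.4]{KS90}.

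\item\label{S5} Let $T_a$ be translation by $a$ in the variable $t$. For $a\ge0$ there are natural transformations $\tau_a:\mathrm{id}\to T_a$, compatible with composition, which extend the restriction maps $\kk_{[0,\infty)}\to\kk_{[a,\infty)}$. If $X$ is compact and displaceable, then $\tau_a=0$ on $\T_X(Q)$ for all sufficiently large $a$ \cite{Tam18,GS14,AI20}.
\end{enumerate}

We use two consequences of \ref{S3}. The first is \emph{involutivity}: if $\rs(F)$ is compact and $h$ vanishes on it, then uniqueness applied to the constant family shows that the flow of $h$ preserves $\rs(F)$. In particular, if $\rs(F)$ lies in a closed coisotropic submanifold, it is a union of characteristic leaves.

The second concerns autonomous $h_1,h_2$ and compact $\rs(F)$. Composing the kernels of \cite{GKS12} gives a family $G_{s_1,s_2}\cong\Phi_{s_2h_2}\Phi_{s_1h_1}F$, whose reduced microsupport consists of the points:
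\begin{equation}\label{eq:two}
 \big(\varphi_{s_2h_2}(z),\ s_1,s_2,\ -h_1(z),-h_2(z)\big),\qquad z\in\varphi_{s_1h_1}(\rs(F)).
\end{equation}
If $h_1$ and $h_2$ commute, restriction to $s_1=s_2$ gives $\Phi_{h_2}\Phi_{h_1}F\cong\Phi_{h_1+h_2}F$. All of this extends to Hamiltonians which are constant outside a compact set, by putting $\Phi_{h+a}=T_a\Phi_h$.

\subsection{The sheaf of a Hamiltonian graph}\label{sec:graph}

As in \cite{Vit92}, identify $\overline{\R^{2n}}\times\R^{2n}$ linearly with $T^*\R^{2n}\subset T^*S^{2n}$, so that the diagonal becomes the zero section. Let $h$ be an autonomous compactly supported function on $\R^{2n}$, and let $a\in\R$. The \emph{lift} of $h+a$ is the function $\chi(z)h(z')+a$ on $T^*S^{2n}$. Here $\chi$ is a cut-off function equal to $1$ on a ball containing all the supports under consideration.

Let $\LL(h+a)$ be the image of $\kk_{S^{2n}\times[0,\infty)}$ under the autoequivalence associated to the lift. Its reduced microsupport is the compactified graph of $\varphi_h$. It is the constant sheaf $\kk$ for $t\gg0$, and it restricts to $\kk_{[a,\infty)}$ over the point $\infty$. We call a morphism between two such sheaves \emph{essential} if it is non-zero for $t\gg0$.

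\begin{enumerate}[resume*=facts]
\item\label{S6} For $H\ge0$ autonomous and compactly supported on $\R^{2n}$, the number $c(H)$ is the infimum of those $a$ for which there is an essential morphism $\LL(0)\to T_a\LL(-H)$. The set of such $a$ is a half-line, by composition with $\tau$.
\end{enumerate}

This is the standard comparison between sheaves, generating functions and Floer theory; see \cite[\S5]{GV24}. In brief, the morphisms in \ref{S6} compute the cohomology of a generating function for the graph of $\varphi_H^{-1}$, relative to its sublevel set at $-a$. The essential ones are those representing the class $1\in H^0(S^{2n})$. So the infimum is the invariant $-c_-(\varphi_H^{-1})=c_+(\varphi_H)$ of \cite{Vit92}, which agrees with the Floer-theoretic invariant by \cite{Vit18}. As a check on signs, both sides equal $\max H$ when $H$ is $C^2$-small.

\end{document}
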